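\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\supp}{\operatorname{supp}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Global smooth solutions of nonlinear Schr\"odinger equations with arbitrary smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the global existence problem for nonlinear Schr\"odinger equations with non-decaying data in dimensions $d\ge2$. For every odd power and either sign of the nonlinearity, we show that every smooth datum has a global smooth solution. For bounded data the solution can be chosen in $L^q_{t,\rm loc}L^\infty_x$ for any $q$ smaller than the power. We do not decide whether there is a global solution that is bounded on every finite time interval.

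For $d\ge3$, we also show that uniqueness fails for smooth solutions in $C_tL^2_x$, and that every translation-invariant law of smooth data extends to a translation-invariant law of global smooth solutions.
\end{abstract}

\section{Introduction and main results}

Dodson, Soffer and Spencer~\cite{DSS} studied nonlinear Schr\"odinger equations with bounded data that do not decay at infinity. For such data the conserved quantities are infinite, and there is no finite speed of propagation to localize them. Local solutions exist, for instance in the modulation space $M_{\infty,1}$ \cite{BO}. The known global results use additional structure, such as periodicity, finite Ginzburg--Landau energy~\cite{Gerard}, or, on the line, integrability or an invariant Gibbs measure~\cite{Bourgain,BS}. To our knowledge, it has been unknown even for the defocusing cubic equation in $\bR^2$ and $\bR^3$ whether every smooth bounded datum has any global solution. We answer this existence question.

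\subsection{}
Throughout, $d\ge2$ and $F(u)=g(|u|^2)u$, where $g$ is a real polynomial of degree $m\ge1$ with leading coefficient $\sigma\ne0$. We put $p=2m+1$ and $L=i\partial_t+\Delta$, and consider the equation
\begin{equation}\label{NLS}
Lu=F(u).
\end{equation}
This includes the focusing and defocusing odd powers and the Gross--Pitaevskii equation. A \emph{global smooth solution} is a function $u\in C^\infty(\bR\times\bR^d)$ that satisfies~\eqref{NLS} at every point.

\begin{theorem}\label{thm1}
For every $u_0\in C^\infty(\bR^d)$ there is a global smooth solution with $u(0,\cdot)=u_0$.
\end{theorem}

The theorem covers equations whose finite-energy solutions can blow up, including the energy-supercritical defocusing equations of~\cite{MRRS}. This is possible because our solutions receive waves from spatial infinity.

\subsection{}
These waves can be made small in several norms, and the solution can be made to follow any prescribed motion. Put
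\[
r_*=\min\Bigl(d,\ \frac{dp}{d+1}\Bigr).
\]
Then $r_*=2$ for $d=2$, and $r_*>2$ for $d\ge3$.

\begin{theorem}\label{thm2}
Let $v\in C^\infty(\bR\times\bR^d)$, and let $\Theta$ be a positive continuous function on $\bR\times\bR^d$.

\smallskip\noindent{\rm (A)} For $1\le r<r_*$, there is a global smooth solution $u$ with $u(0)=v(0)$ such that
\[
\Theta(u-v)\in C(\bR;L^r(\bR^d))\qquad\text{and}\qquad \|\Theta(u-v)\|_{L^\infty_tL^r_x}\le1 .
\]

\smallskip\noindent{\rm (B)} For $1\le q<p$, there is a global smooth solution $u$ with $u(0)=v(0)$ such that
\[
\|\Theta(u-v)\|_{L^q_tL^\infty_x}\le1 .
\]

\smallskip\noindent In both cases $u$ can be chosen so that $u(t)-v(t)$ is a Schwartz function for a.e.\ $t$.
\end{theorem}

Suppose that $u_0$ and all its derivatives are bounded, and take $v(t,x)=u_0(x)$. Part~(B) gives a global smooth solution in $L^q_{t,\rm loc}L^\infty_x$ that has bounded derivatives of all orders at almost every time. For $d\ge3$, part~(A) gives one whose mass in unit balls is bounded uniformly in space and time.

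This falls short of global well-posedness in the bounded class. We do not show that the unique local solution of~\cite{BO} stays bounded, and Theorem~\ref{thm2} gives no information about that question.

\subsection{}
For the linear equation, a solution in $C_tL^2_x$ is determined by its initial value. Uniqueness for~\eqref{NLS} in $C_tH^s_x$ without auxiliary conditions was studied by Kato~\cite{Kato}. Christ~\cite{Christ} constructed non-unique generalized solutions of the cubic equation on the circle in $C_tH^s_x$ with $s<0$. We obtain non-uniqueness for classical solutions.

\begin{theorem}\label{thm3}
Let $u_0\in C^\infty\cap L^2\cap L^\infty(\bR^d)$.

\smallskip\noindent{\rm (A)} For every $1\le q<p$, there are infinitely many global smooth solutions with datum $u_0$ in $L^q_{\rm loc}(\bR;L^2\cap L^\infty)$. If $d\ge3$, there are also infinitely many in $C(\bR;L^2)$.

\smallskip\noindent{\rm (B)} There is at most one global smooth solution with datum $u_0$ in $L^p_{\rm loc}(\bR;L^2\cap L^\infty)$.
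\end{theorem}

In particular, the range $q<p$ in Theorem~\ref{thm2}B is sharp. Also, the defocusing cubic equation in $\bR^3$ has a non-zero smooth solution that is continuous in $L^2$ and vanishes at $t=0$.

\subsection{}
We call a random function \emph{homogeneous} if its law is invariant under spatial translations.

\begin{theorem}\label{thm4}
Let $d\ge3$, let $\e>0$, and let $v$ be a homogeneous random element of $C^\infty(\bR\times\bR^d)$. On an extension of the probability space there is a random global smooth solution $u$ such that $u(0)=v(0)$, the pair $(u,v)$ is homogeneous, and
\[
\bE\,|u(t,x)-v(t,x)|^2\le\e^2\qquad\text{for all } t,x.
\]
\end{theorem}

Thus every translation-invariant probability measure on $C^\infty(\bR^d)$ is the initial law of a homogeneous global smooth solution. No moment assumption is needed. The choice $v(t,x)=t$ shows that homogeneous solutions are not unique, even for the zero datum.

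\subsection{}
The existence statements all follow from one approximation lemma. A \emph{frame} is an orthonormal pair $(e',e'')$ in $\bR^d$. Its \emph{lines through} $\xi$ are
\[
\xi+\bR e',\qquad \xi+\bR e'',\qquad \xi+\bR(e'+e'').
\]
Let $K$ be a compact subset of an open set $\Omega\subset\bR^d$; both may be empty. We call the pair $(K,\Omega)$ \emph{admissible} if every $\xi\notin\Omega$ has a frame whose lines through $\xi$ miss $K$. We denote by $\cN$ one of the norms $L^\infty_tL^r_x$ with $1\le r<r_*$, or $L^q_tL^\infty_x$ with $1\le q<p$.

\begin{lemma}\label{main}
Let $(K,\Omega)$ be admissible, let $D\supset\Omega$ be a bounded open set, and let $D_0$ be a compact set with $K\subset D_0\subset D$. Let $0<T<T'$, $k\ge1$ and $\e>0$. Suppose that $v\in C^\infty([0,\infty)\times\bR^d)$ solves~\eqref{NLS} on $[0,T]\times\Omega$. Then there is a smooth function $h$, compactly supported in $[0,T'+1)\times D$, such that $h(0)=0$ and

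\smallskip\noindent{\rm (a)} $v+h$ solves~\eqref{NLS} on $[0,T']\times D_0$;

\smallskip\noindent{\rm (b)} all space-time derivatives of $h$ of order at most $k$ are bounded by $\e$ on $[0,T]\times K$;

\smallskip\noindent{\rm (c)} $\|h(t)\|_{C^k(\bR^d)}\le\e$ for all $t$ outside a set of measure at most $\e$;

\smallskip\noindent{\rm (d)} $\cN(h)\le\e$.
\end{lemma}

To prove it, we regard $Lv-F(v)$ as a force. We reproduce this force by collisions of three trains of short, fast pulses that travel along the lines of a frame. Since the lines miss $K$, the solution barely changes there.

Several ingredients are known from other settings.
\begin{itemize}
\item Producing a force from the nonlinear interaction of fast oscillations is the method of Agrachev and Sarychev~\cite{AS}, applied to the cubic Schr\"odinger equation in~\cite{Sarychev}.
\item For resonant rectangles and the geometric optics expansion, see~\cite{CKSTT,CDS}.
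\item Travelling concentrated pulses and concentration in time are used in convex integration by Modena and Sattig~\cite{MS} and by Cheskidov and Luo~\cite{CL}.
\item Enciso and Peralta-Salas~\cite{EP} proved Runge-type theorems for the linear Schr\"odinger equation and applied them perturbatively to the Gross--Pitaevskii equation.
\item Invariant measures were built by successive Runge approximations by Weiss~\cite{Weiss}, and on nested squares separated by corridors by Buhovsky, Gl\"ucksam, Logunov and Sodin~\cite{BGLS}. We use this scheme to prove Theorem~\ref{thm4}.
\end{itemize}

\section{Averaging and geometric optics}

In this section $J=[0,T_1]$, $\kappa>d/2$ is an integer, and $H^\infty=\bigcap_jH^j(\bR^d)$.

\subsection{An averaging lemma}
Consider the problem
\begin{equation}\label{poly}
Ly=\sum_{\alpha+\beta\le p}c_{\alpha\beta}(t,x)\,y^\alpha\bar y^\beta,\qquad y(0)=y_0\in H^\infty,
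\end{equation}
where the coefficients $c=(c_{\alpha\beta})$ belong to $L^\infty(J;H^j)$ for every $j$. Since $H^\kappa$ is an algebra, there is a unique local solution, and it continues as long as its $H^\kappa$ norm stays bounded. By the usual tame product estimate, it is continuous with values in every $H^j$.

\begin{lemma}\label{aver}
Suppose that~\eqref{poly} has a solution $y$ on $J$. Let $c^l$ be coefficients of the same kind, bounded in $L^\infty(J;H^\kappa)$, such that
\[
\Gamma^l(t)=\int_0^t(c^l-c)\,d\tau\longrightarrow0\quad\text{in }H^{\kappa+2},\text{ uniformly on }J.
\]
Then for large $l$ the solution $y^l$ with coefficients $c^l$ and datum $y_0$ exists on $J$, and $y^l\to y$ in $C(J;H^\kappa)$.
\end{lemma}

\begin{proof}
The function $y$ is bounded in $H^{\kappa+2}$ and Lipschitz with values in $H^\kappa$. For $Y=y^\alpha\bar y^\beta$, integration by parts gives
\[
\int_0^te^{i(t-\tau)\Delta}(c^l_{\alpha\beta}-c_{\alpha\beta})Y\,d\tau
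=\Gamma^l_{\alpha\beta}(t)Y(t)+\int_0^te^{i(t-\tau)\Delta}\bigl(i\Delta(\Gamma^l_{\alpha\beta}Y)-\Gamma^l_{\alpha\beta}\partial_\tau Y\bigr)\,d\tau .
\]
The right-hand side tends to zero in $C(J;H^\kappa)$. As long as $\|y^l-y\|_{H^\kappa}\le1$, Duhamel's formula therefore gives
\[
\|(y^l-y)(t)\|_{H^\kappa}\le o(1)+C\int_0^t\|y^l-y\|_{H^\kappa}\,d\tau,
\]
with $C$ independent of $l$. Gronwall's inequality and a continuity argument finish the proof.
\end{proof}

\subsection{Pulse trains}
Fix a frame $(e',e'')$. For $n\in\bZ^2$ put $e_n=n_1e'+n_2e''$, and let
\[
\cR=\{(1,0),\,(0,1),\,(1,1)\}.
\]
The lines $\bR e_n$, $n\in\cR$, meet at angles of at least $\pi/4$, and $1/\sin(\pi/8)<3$. Hence
\begin{equation}\label{tubes}
\text{a point within distance $\ell$ of two of these lines lies within $3\ell$ of the origin.}
\end{equation}

Fix a smooth radial function $a\ge0$, supported in the unit ball, with $a(0)>0$. For $0<\delta<\frac14$, $s\in\bR/\bZ$ and $\theta\in(\bR/2\pi\bZ)^2$, put
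\[
a_n(x,s)=\sum_{l\in\bZ}a\Bigl(\frac{x-2(s-l)e_n}{\delta}\Bigr),\qquad
W(x,s,\theta)=\sum_{n\in\cR}a_n(x,s)\,e^{in\cdot\theta}.
\]
Then $(\partial_s+2e_n\cdot\nabla)a_n=0$. Moreover, for every ball $B$ and all $s,\theta$,
\begin{equation}\label{size}
|W|\le3\max a,\qquad \bigl|\{x\in B\colon W(x,s,\cdot)\not\equiv0\}\bigr|\le C\delta^d,
\end{equation}
where $C$ depends only on $d$ and the radius of $B$.

A \emph{train} is a function $\la\omega W(x-\xi,s,\theta)$ with $\la\ge1$, $|\omega|=1$ and $\xi\in\bR^d$. Its \emph{lines} are the lines of its frame through $\xi$. We write $\langle\cdot\rangle$ for the mean over $(s,\theta)$.

\begin{lemma}\label{mean}
There is a non-zero function $b\in C_c^\infty(\bR^d)$, $b\ge0$, independent of $\delta$, such that for all $y\in\mathbb C$,
\[
\langle F(y+\la\omega W)\rangle-F(y)=\sigma\omega\la^p\delta\,b(x/\delta)+\sum_{\alpha+\beta\le p-1}\gamma_{\alpha\beta}(x)\,y^\alpha\bar y^\beta .
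\]
The functions $\gamma_{\alpha\beta}$ are smooth, and $\|\gamma_{\alpha\beta}\|_{L^1(B)}\le C_B\la^{p-1}\delta^d$ for every ball $B$.
\end{lemma}

\begin{proof}
Expand the left-hand side. The terms of degree between $1$ and $p-1$ in $(W,\overline W)$ give the sum, and~\eqref{size} bounds their coefficients. The term of degree $p$ is $\sigma\omega\la^p\langle W^{m+1}\overline W^m\rangle$.

In a monomial of $W^{m+1}\overline W^m$, let $d_n$ be the number of factors $a_n$ taken from $W$ minus the number taken from $\overline W$. Then $\sum_nd_n=1$, and the monomial survives averaging in $\theta$ exactly when $\sum_nd_nn=0$. These conditions force $d_{(1,0)}=d_{(0,1)}=1$ and $d_{(1,1)}=-1$. Such monomials exist since $m\ge1$. So the mean in $\theta$ is a non-zero polynomial $Q$ in the three functions $a_n$, has non-negative coefficients, and is divisible by their product.

If this product is non-zero, then $|x|\le3\delta$ by~\eqref{tubes}. Consequently only an integer $l$ with $|s-l|\le2\delta$ contributes to each $a_n$, and there is at most one such integer. Thus $\langle W^{m+1}\overline W^m\rangle=\delta\,b(x/\delta)$, where
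\[
b(x)=\int_\bR Q\bigl((a(x-2se_n))_{n\in\cR}\bigr)\,ds .
\]
Clearly $b\ge0$ and $b(0)>0$.
\end{proof}

A change of frame only rotates $b$, so $b_0=\int b>0$ does not depend on the frame.

\subsection{A geometric optics lemma}
Let $w_1,\dots,w_I$ be trains with the same $\delta$, possibly with different frames. Let $\psi_1,\dots,\psi_I\in C_c^\infty((0,T_1))$ have disjoint supports. Put
\[
w=\sum_\iota\psi_\iota(t)\,w_\iota,\qquad S=\bigcup_\iota\supp\psi_\iota,\qquad M=\kappa+2 .
\]
Let $Z$ be the set of points $(t,x)$ such that, for some $\iota$, we have $t\in\supp\psi_\iota$ and $x$ is within distance $3^M\delta$ of a line of $w_\iota$.

A \emph{profile} is a smooth function $U(t,x,s,\theta)=\sum_nU_n(t,x,s)e^{in\cdot\theta}$ with finitely many modes that is independent of $(s,\theta)$ for $t\notin S$. For $N\ge1$ we put
\[
[U]_N(t,x)=U\bigl(t,\,x,\,Nt,\,Ne'\cdot x-N^2t,\,Ne''\cdot x-N^2t\bigr),
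\]
using the frame of $w_\iota$ when $t\in\supp\psi_\iota$. This is a smooth function of $(t,x)$.

\begin{lemma}\label{optics}
Let $\chi\in C_c^\infty(\bR^d)$, and let $y\in C^\infty(J;H^\infty)$ solve
\begin{equation}\label{meaneq}
Ly=\chi\,\langle F(y+w)\rangle .
\end{equation}
For large $N$ there are functions $u_N\in C^\infty(J\times\bR^d)$ with $u_N(0)=y(0)$ that solve~\eqref{NLS} on $J\times\{\chi=1\}$ and satisfy the following as $N\to\infty$, uniformly for bounded $x$:

\smallskip\noindent{\rm (i)} $u_N-y-[w]_N\to0$;

\smallskip\noindent{\rm (ii)} outside $Z$, the spatial derivatives of $u_N-y$ of all orders less than $\kappa-d/2$ tend to zero.
\end{lemma}

\subsection{Proof of Lemma~\ref{optics}}

\subsubsection{The profile equations}
For a profile $U$ we have $L[U]_N=[N^2\cA U+N\cB U+LU]_N$, where
\[
(\cA U)_n=(n_1+n_2-n_1^2-n_2^2)\,U_n,\qquad (\cB U)_n=i(\partial_s+2e_n\cdot\nabla)U_n .
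\]
The multiplier of $\cA$ vanishes exactly for $n\in\cR\cup\{0\}$. Also $\langle\cA U\rangle=\langle\cB U\rangle=0$.

We look for $U=\sum_{j=0}^MN^{-j}U^j$ with $U^0=y+w$. Let $F^j$ be the coefficient of $N^{-j}$ in $F(U)$. It is a polynomial in $U^0,\dots,U^j$ and their conjugates, and for $j\ge1$ it is real-affine in $U^j$. The equations to be solved are
\[
\cA U^j+\cB U^{j-1}+LU^{j-2}=\chi F^{j-2},\eqno(E_j)
\]
where terms with a negative index are zero.

Suppose that $U^0,\dots,U^{j-1}$ have been chosen so that the following hold: the equations $(E_0),\dots,(E_{j-1})$, the modes $\cR\cup\{0\}$ of $(E_j)$, and the mean of $(E_{j+1})$. For $j=1$ this is true, by $\cA U^0=\cB U^0=0$ and~\eqref{meaneq}. Put $G=\chi F^{j-1}-LU^{j-1}$, so that $\langle G\rangle=0$. We define $U^j$ in four steps.
\begin{enumerate}
\item For $n\notin\cR\cup\{0\}$, we find $U^j_n$ from $(E_j)$ by division.
\item For $n\in\cR$, we solve the $n$th mode of $(E_{j+1})$ by
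\[
U^j_n(t,x,s)=-i\int_0^{\,e_n\cdot x/(2|e_n|^2)}G_n(t,\,x-2\tau e_n,\,s-\tau)\,d\tau .
\]
\item We let $U^j_0-\langle U^j\rangle$ be the primitive of $-iG_0$ in $s$ that has mean zero. It is periodic since $\langle G\rangle=0$. This solves the zero mode of $(E_{j+1})$.
\item We find $y^j=\langle U^j\rangle$ from $Ly^j=\chi\langle F^j\rangle$ and $y^j(0)=0$. This is the mean of $(E_{j+2})$. It is a real-linear equation whose coefficients and source are smooth and compactly supported in $x$. Hence $y^j\in C^\infty(J;H^\infty)$.
\end{enumerate}
This continues the induction. For $t\notin S$ the first three steps give zero, so each $U^j$ is a profile. In particular, $U^j$ vanishes at $t=0$ for $j\ge1$.

\subsubsection{The supports}
Fix $\iota$ and consider $t\in\supp\psi_\iota$. Let $\xi$ be the centre of $w_\iota$. We say that $U\in\cC(\ell)$ if, for each $n\ne0$,
\begin{itemize}
\item $U_n$ is supported within distance $\ell$ of $\xi+\bR e_\nu$ when $n$ is an integer multiple of some $\nu\in\cR$;
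\item $U_n$ is supported within distance $\ell$ of $\xi$ otherwise.
\end{itemize}
No condition is imposed on the zero mode. The class $\cC(\ell)$ is preserved by differentiation, conjugation, multiplication by $\chi$, and the operations in steps 1--4.

A polynomial in elements of $\cC(\ell)$ belongs to $\cC(3\ell)$. Indeed, consider a product of Fourier modes, at least one of which has a non-zero index. If all the indices are multiples of the same $\nu\in\cR$, so is their sum, and the product is supported near the corresponding line. In every other case the product is supported within $3\ell$ of $\xi$, by~\eqref{tubes}.

Since $U^0\in\cC(\delta)$, we get $U^j\in\cC(3^j\delta)$. Hence $U^0,\dots,U^M$ are independent of $\theta$ outside $Z$. Consequently, the function
\[
z=\sum_{j=0}^MN^{-j}[U^j]_N
\]
has properties (i) and (ii), and $z(0)=y(0)$.

\subsubsection{The remainder}
Put $E=Lz-\chi F(z)$. By $(E_0),\dots,(E_M)$, on $J\times\supp\chi$ we have
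\[
|\nabla_x^jz|\le C_jN^j,\qquad |\nabla_x^jE|\le C_jN^{j+1-M}.
\]
Let $\rho$ solve
\[
L\rho=\chi\bigl(F(z+\rho)-F(z)\bigr)-\chi E,\qquad \rho(0)=0.
\]
This problem has the form~\eqref{poly}. We use the norm $\|\rho\|_*=N^{-d/2}\|\rho(\cdot/N)\|_{H^\kappa}$, which $e^{it\Delta}$ preserves. It satisfies
\[
\|\rho_1\rho_2\|_*\le CN^{d/2}\|\rho_1\|_*\|\rho_2\|_*,\qquad \|\rho\|_{H^\kappa}\le N^\kappa\|\rho\|_* .
\]
As long as $N^{d/2}\|\rho\|_*\le1$, the bounds on $z$ and $E$ give
\[
\|\rho(t)\|_*\le CN^{1-M}+C\int_0^t\|\rho\|_*\,d\tau,
\]
with $C$ independent of $N$. Since $M-1=\kappa+1>d/2$, for large $N$ the solution exists on $J$ and $\|\rho\|_*\le CN^{-\kappa-1}$. Thus $\|\rho\|_{H^\kappa}\le C/N$.

The function $u_N=z+\rho$ is smooth and solves~\eqref{NLS} wherever $\chi=1$. By the Sobolev embedding it satisfies (i) and (ii). \hfill$\Box$

\section{Proof of Lemma~\ref{main}}

\subsection{Preparation}
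Put $J=[0,T'+1]$ and fix an integer $\kappa>2k+d/2$. The statement involves $v$ only on $J\times D$. After multiplying by a cut-off function equal to one on $D$, we may assume that $v$ has compact support in $x$. Fix $\chi\in C_c^\infty(\bR^d)$ equal to one on a ball containing this support and $D$. Then
\begin{equation}\label{forced}
Lv=\chi F(v)+f,
\end{equation}
where $f$ is smooth, $\chi f=f$, and $f=0$ on $[0,T]\times\Omega$.

Fix an exponent $\gamma>\max\bigl(1,\frac{d+1}p\bigr)$ such that
\begin{equation}\label{gamma}
\gamma<\frac dr\quad\text{if }\cN=L^\infty_tL^r_x,\qquad\qquad \gamma>\frac{d+1}{p-q}\quad\text{if }\cN=L^q_tL^\infty_x .
\end{equation}
This is possible since $r<r_*$ and $q<p$. All our trains will have amplitude $\la=\delta^{-\gamma}$.

Let $\e_1>0$. By Lemma~\ref{aver} there is $\e_2>0$ with the following property. If the coefficients of~\eqref{forced}, including $f$, are changed by at most $3\e_2$ in $L^\infty(J;H^{\kappa+2})$, then the solution with datum $v(0)$ exists on $J$ and is within $\e_1$ of $v$ in $C(J;H^\kappa)$.

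\subsection{Decomposing the force}
Divide $J$ into finitely many intervals, with $T$ among the division points. On each interval replace $f$ by its value $\tilde f$ at the left endpoint. For a fine partition this changes $f$ by at most $\e_2$.

On each interval we write $\tilde f$ as a finite sum
\[
\tilde f=\sigma\sum_j\omega_j\varphi_j,\qquad \omega_j\in\{\pm1,\pm i\},\quad \varphi_j\in C_c^\infty(\bR^d),\quad\varphi_j\ge0,
\]
and attach a frame to each $j$. For intervals contained in $[0,T]$ we require that the lines of this frame through the points of $\supp\varphi_j$ stay at a positive distance from $K$.

Such a decomposition exists. On these intervals $\supp\tilde f$ is a compact set disjoint from $\Omega$. By admissibility and the compactness of $K$, it is covered by finitely many balls, on each of which a single frame works. We split $\tilde f$ by a subordinate partition of unity. A real test function in a ball is a difference of two non-negative test functions in the same ball, and we apply this to the real and imaginary parts of each piece.

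\subsection{Reproducing the force on average}
Let $W_j$ be the function $W$ built from the $j$th frame. On each interval we replace $\tilde f$ by
\begin{equation}\label{relaxed}
\chi\sum_j\int\Bigl(\bigl\langle F\bigl(y+\la\omega_jW_j(\cdot-\xi)\bigr)\bigr\rangle-F(y)\Bigr)\,d\mu_j(\xi),
\qquad d\mu_j=\frac{\varphi_j(\xi)\,d\xi}{b_0\la^p\delta^{d+1}} .
\end{equation}
We compute this polynomial in $y,\bar y$ by Lemma~\ref{mean}.

The leading terms give $\chi\sigma\sum_j\omega_j\,\varphi_j*\bigl(b_0^{-1}\delta^{-d}b(\cdot/\delta)\bigr)$, where $b$ corresponds to the $j$th frame. As $\delta\to0$ this tends to $\tilde f$ in $H^{\kappa+2}$.

The other coefficients are sums of functions $\chi\,(\varphi_j*\gamma_{\alpha\beta})/(b_0\la^p\delta^{d+1})$. Putting the derivatives on $\varphi_j$, we bound their $H^{\kappa+2}$ norms by
\[
C\,\frac{\la^{p-1}\delta^d}{\la^p\delta^{d+1}}=\frac C{\la\delta}=C\delta^{\gamma-1}\longrightarrow0 .
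\]

Let $\eta$ be the largest total mass of $\sum_j\mu_j$ over the intervals. Then
\[
\eta\le C\delta^{\gamma p-d-1}\longrightarrow0 .
\]
By~\eqref{gamma}, we also have $\la\delta^{d/r}\to0$ in the first case and $\la\eta^{1/q}\to0$ in the second.

We now fix $\delta$ so small that
\begin{itemize}
\item replacing $\tilde f$ by~\eqref{relaxed} changes the coefficients by at most $\e_2$;
\item $\eta<1$ and $\eta|J|\le\e$;
\item $\la\delta^{d/r}\le\e_1$, or $\la\eta^{1/q}\le\e_1$, respectively;
\item all the lines used on $[0,T]$ are at distance more than $3^{\kappa+2}\delta$ from $K$.
\end{itemize}

For this $\delta$, the coefficients of the integrand in~\eqref{relaxed}, multiplied by $\chi$, depend continuously on $\xi$ in $H^{\kappa+2}$. So we may replace each $\mu_j$ by a finitely supported measure of the same mass on $\supp\varphi_j$, at the cost of one more error $\e_2$.

On each interval we have arrived at an equation
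\begin{equation}\label{convex}
Ly=\chi\Bigl(1-\sum_\nu m_\nu\Bigr)F(y)+\chi\sum_\nu m_\nu\langle F(y+w_\nu)\rangle,
\end{equation}
with finitely many trains $w_\nu$ and weights $m_\nu>0$, $\sum_\nu m_\nu\le\eta$. Its solution with datum $v(0)$ exists on $J$ and is within $\e_1$ of $v$ in $C(J;H^\kappa)$.

\subsection{Switching between the trains}
Divide each interval into $l$ equal parts. In each part choose disjoint open subintervals of relative lengths $m_\nu$, and assign the train $w_\nu$ to the $\nu$th of them. For each subinterval take a function $\psi$ with $0\le\psi\le1$, smooth and compactly supported in it, that equals one outside a subset of relative measure $1/l$. The sum of all the products $\psi(t)w_\nu$ is a profile $w$ of the kind considered in Lemma~\ref{optics}, and $|S|\le\eta|J|$.

As $l\to\infty$, the coefficients of~\eqref{meaneq} stay bounded in $L^\infty(J;H^{\kappa+2})$. Their primitives in time converge uniformly to those of~\eqref{convex}. By Lemma~\ref{aver}, we can fix $l$ so that~\eqref{meaneq} has a solution on $J$ with
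\[
y(0)=v(0),\qquad \|y-v\|_{C(J;H^\kappa)}\le2\e_1 .
\]
The coefficients are now smooth in $t$, so $y\in C^\infty(J;H^\infty)$.

\subsection{Completing the proof}
Fix a smooth function $\zeta$, compactly supported in $[0,T'+1)\times D$, that equals one near $[0,T']\times D_0$. Let $u_N$ be given by Lemma~\ref{optics}, and put
\[
h=\zeta\,(u_N-v)
\]
with large $N$. Then $h(0)=0$, and (a) holds. The constants $C$ below do not depend on $\e_1$.

The set $Z$ misses both $[0,T]\times K$ and $(J\setminus S)\times\bR^d$. By (ii) and the Sobolev embedding, the spatial derivatives of $h$ of order at most $2k$ are bounded by $C\e_1$ on these two sets. For small $\e_1$ this gives~(c).

Both $u_N$ and $v$ solve~\eqref{NLS} on $[0,T]\times\Omega$. There, their space-time derivatives of order at most $k$ are the same polynomials in their spatial derivatives of order at most $2k$ and the conjugates of these. For small $\e_1$ this gives~(b).

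Finally, (i) gives $\cN(h)\le\cN(\zeta[w]_N)+C\e_1$. At each time at most one train is present, and none is present for $t\notin S$. So by~\eqref{size},
\[
\|\zeta[w]_N\|_{L^\infty_tL^r_x}\le C\la\delta^{d/r},\qquad
\|\zeta[w]_N\|_{L^q_tL^\infty_x}\le C\la\eta^{1/q}.
\]
Hence $\cN(h)\le C\e_1$, which gives (d) for small $\e_1$. \hfill$\Box$

\section{Proof of Theorems~\ref{thm1}, \ref{thm2} and~\ref{thm3}}

In all the theorems it suffices to work with $t\ge0$. Indeed, \eqref{NLS} is invariant under $u(t,x)\mapsto\overline{u(-t,x)}$. Moreover, two smooth solutions on the half-spaces $\pm t\ge0$ with the same datum join smoothly, because the equation determines all their time derivatives at $t=0$.

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}}
Let $B_R$ be the open ball of radius $R$ about the origin. The pair $(\overline B_{R/2},B_R)$ is admissible. Indeed, given $|\xi|\ge R$, choose a frame with $e'-e''$ parallel to $\xi$. Its lines through $\xi$ are at distance at least $|\xi|/\sqrt2$ from the origin.

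Put $v_0=v$ and define $v_j=v_{j-1}+h_j$ inductively. Here $h_j$ is given by Lemma~\ref{main}, applied to $v_{j-1}$ with
\[
T=j-1,\quad T'=j,\quad K=\overline B_{(j-1)/2},\quad\Omega=B_{j-1},\quad D_0=\overline B_j,\quad D=B_{j+1},\quad k=j,
\]
and with
\[
\e_j=2^{-j-1}(j+2)^{-j}\Bigl(1+\max_{[0,j+1]\times\overline B_{j+1}}\Theta\Bigr)^{-1}.
\]
For $j=1$ we take $K=\Omega=\emptyset$ and $T=\frac12$ instead.

By (b), the sequence $v_j$ converges in $C^\infty([0,\infty)\times\bR^d)$. By (a), the limit $u$ solves~\eqref{NLS}, and $u(0)=v(0)$. By (d), $\sum_j\cN(\Theta h_j)\le\frac12$. This proves the norm bounds in (A) and (B), and also the continuity in (A).

By (c) and the Borel--Cantelli lemma, for a.e.\ $t$ we have $\|h_j(t)\|_{C^j}\le\e_j$ for all large $j$. Since $h_j(t)$ is supported in $B_{j+1}$, for such $t$ the series $\sum_jh_j(t)$ converges in the Schwartz space. This proves Theorem~\ref{thm2}. Taking $v(t,x)=u_0(x)$ gives Theorem~\ref{thm1}. \hfill$\Box$

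\subsection{Proof of Theorem~\ref{thm3}A}
Fix a non-zero $\varphi\in C_c^\infty(\bR^d)$. Apply Theorem~\ref{thm2} to the functions $u_0(x)+jt\varphi(x)$, $j=1,2,\dots$. In part~(B) take $\Theta=(1+|x|)^d$. In part~(A), for $d\ge3$, take $\Theta=1$ and $r=2$. The resulting solutions have datum $u_0$ and lie in the required classes. Their norms in $L^1((0,1);L^2)$ tend to infinity with $j$, so infinitely many of them are distinct. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm3}B}
Let $u_1,u_2$ be two such solutions. Put $h=u_1-u_2$ and $G=Lh=F(u_1)-F(u_2)$. Then
\[
\|G(t)\|_2\le V(t)\|h(t)\|_2,\qquad V=C\bigl(1+\|u_1\|_\infty+\|u_2\|_\infty\bigr)^{p-1}\in L^{p/(p-1)}_{\rm loc}.
\]
By H\"older's inequality, $G\in L^1_{\rm loc}(\bR;L^2)$.

Fix $t>0$ with $h(t)\in L^2$, a Schwartz function $\varphi$, and $\zeta\in C_c^\infty(\bR^d)$ equal to one near the origin. Test the equation $Lh=G$ on $[0,t]\times\bR^d$ against $\zeta(x/R)\,e^{i(\tau-t)\Delta}\varphi$. The commutator of $\Delta$ with the cut-off contributes $O(R^{-1})\int_0^t\|h\|_2\,d\tau$. Letting $R\to\infty$ and taking the supremum over $\|\varphi\|_2=1$, we get
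\[
\|h(t)\|_2\le Y(t):=\int_0^t\|G\|_2\,d\tau\qquad\text{for a.e. }t>0 .
\]
Thus $Y'\le VY$ a.e.\ and $Y(0)=0$. Hence $Y=0$, and so $h=0$. \hfill$\Box$

\section{Proof of Theorem~\ref{thm4}}

\subsection{Random grids}
Put $\ell_j=10\cdot2^j$ for $j\ge1$. Independently of $v$, choose a point $(\xi_j)$ of the compact group $\varprojlim\bR^d/\ell_j\bZ^d$ according to Haar measure. The points of $\xi_j+\ell_j\bZ^d$ are the vertices of a tiling by cubes of side $\ell_j$, which we call \emph{$j$-cubes}. Each $j$-cube with $j\ge2$ is the union of $2^d$ cubes of the previous generation. The joint law of $v$ and all the tilings is translation-invariant.

For a cube $Q$, let $Q^{(a)}$ be the set of its points at distance at least $a$ from $\partial Q$. For a $j$-cube $Q$ with $j\ge2$, put
\[
K_Q=\bigcup_{Q'}Q'^{(2)},\qquad \Omega_Q=\bigcup_{Q'}\operatorname{int}Q'^{(1)},
\]
where $Q'$ runs over the $(j-1)$-cubes in $Q$. For $j=1$ both sets are empty.

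The pair $(K_Q,\Omega_Q)$ is admissible. Indeed, $\Omega_Q$ is a product of subsets of the coordinate axes. So every $\xi\notin\Omega_Q$ lies on a hyperplane, parallel to a coordinate hyperplane, that misses $\Omega_Q$. Since $d\ge3$, there is a frame parallel to this hyperplane.

\subsection{The construction}
Put $v_0=v$. Suppose that $v_{j-1}$ has been constructed and, if $j\ge2$, solves~\eqref{NLS} on $[0,j-1]\times Q'^{(1)}$ for every $(j-1)$-cube $Q'$. For each $j$-cube $Q$, apply Lemma~\ref{main} to $v_{j-1}$ and the pair $(K_Q,\Omega_Q)$, with
\[
D_0=Q^{(1)},\quad D=\operatorname{int}Q,\quad T=\max(j-1,\tfrac12),\quad T'=k=j,\quad \cN=L^\infty_tL^2_x,
\]
and with accuracy $2^{-j}\e$. We obtain functions $h_Q$ with disjoint supports. Put
\[
h_j=\sum_Qh_Q,\qquad v_j=v_{j-1}+h_j .
\]
Then $v_j$ solves~\eqref{NLS} on $[0,j]\times Q^{(1)}$ for every $j$-cube $Q$.

These choices can be made measurably and equivariantly. For the cube $[0,\ell_j]^d$, consider the pairs $(v,h)$ that satisfy the hypothesis of Lemma~\ref{main}, its support and initial conditions, and (a), (b), (d). They form a Borel subset of a product of two Polish spaces. The Jankov--von Neumann theorem~\cite[Theorem~18.1]{Kechris} states that such a set contains the graph of a universally measurable map defined on its projection to the first factor. We fix one such map for each $j$, and use it in each $j$-cube after translating the cube to $[0,\ell_j]^d$.

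The whole construction then commutes with translations. Hence the sequence $(v,h_1,h_2,\dots)$ is homogeneous.

\subsection{Passing to the limit}
The probability that $B_R$ is not contained in $Q^{(2)}$ for any $j$-cube $Q$ is at most $2d(R+2)/\ell_j$, which is summable in $j$. By the Borel--Cantelli lemma, almost surely every ball lies in such a set for all large $j$. By (b) and (a), the sequence $v_j$ then converges in $C^\infty([0,\infty)\times\bR^d)$ to a solution $u$ with $u(0)=v(0)$. The pair $(u,v)$ is homogeneous.

By (d), the integral of $|h_j(t,\cdot)|^2$ over each $j$-cube is at most $4^{-j}\e^2$, and these cubes have volume greater than one. Averaging over large balls and using homogeneity, we get $\bE|h_j(t,x)|^2\le4^{-j}\e^2$. Minkowski's inequality and Fatou's lemma now give
\[
\bE|u(t,x)-v(t,x)|^2\le\e^2 .
\]
We carry out the same construction for $t\le0$ with the same grids. This completes the proof. \hfill$\Box$

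\end{document}
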